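\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bC}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[$L^1$ estimates, zero sets and factorization]{$L^1$ estimates for $\db$, zero sets and weak factorization in pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that H\"ormander's theorem for $(0,1)$-forms holds in $L^1$, in every pseudoconvex domain of $\bC^n$ and with arbitrary plurisubharmonic weights.

We deduce that, in a smooth balanced pseudoconvex domain, the Blaschke condition with an extra logarithmic factor is sufficient for a divisor to be that of a Nevanlinna function. Some extra factor is needed: the Henkin--Skoda theorem fails in a pseudoconvex domain of finite type in $\bC^3$. Weak factorization of $\cH^1$ and Nehari's theorem fail in the same domain.
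\end{abstract}

\maketitle

\section*{Introduction}

Our starting point is the paper \cite{BG} of Bonami and Grellier. They extend the weak factorization of Coifman, Rochberg and Weiss \cite{CRW} to Hardy--Orlicz spaces, in pseudoconvex domains of finite type which are locally biholomorphic to convex domains. Their method, like most of the $L^1$ theory of holomorphic functions, needs support functions and pointwise estimates of kernels. We ask what remains of this theory when no convexity is available. We consider three basic statements: the solvability of $\db$ in $L^1$, the description of zero sets by the Blaschke condition, and weak factorization. It turns out that the first one holds in all bounded pseudoconvex domains, while the two others fail even in domains of finite type.

H\"ormander's theorem \cite{H1} solves $\db u=f$ in $L^2(e^{-\phi})$ for every bounded pseudoconvex domain and every plurisubharmonic weight $\phi$. There is no such theorem in $L^p$ for $p>2$, as shown by Forn\ae ss and Sibony \cite{FS1,FS2}, and Du \cite{Du} has recently shown that bounded solvability fails in finite type. In one variable, the weighted estimate was proved in \cite{FS1} for $1<p\le2$, and by Berndtsson \cite{Be} for $p=1$. In several variables, $L^1$ estimates have been obtained from integral kernels in special classes of domains, beginning with strictly pseudoconvex ones \cite{Ke}. For general smooth pseudoconvex domains, the kernels of Bonneau and Diederich \cite{BD} give estimates with a loss at the boundary. Our main result is the estimate
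$$\int_\Omega|u|e^{-\phi}\le C_n\operatorname{diam}(\Omega)\int_\Omega|f|e^{-\phi}$$
for $(0,1)$-forms, with no assumption on the boundary. To our knowledge it is new even when $\phi=0$ and $\Omega$ is of finite type.

The proof relies on a factorization. In the disc one passes from $L^1$ to weighted $L^2$ with the help of an outer function. We construct a substitute, a plurisubharmonic majorant, for every integrable function which varies slowly in a K\"ahler metric. The heat flow of the Cheng--Yau metric then reduces any datum to one which is dominated by such a function.

The exponent $1$ is the one needed for zero sets, since the data are then measures. Henkin \cite{He} and Skoda \cite{Sk} proved that, up to a topological condition, the Blaschke condition characterizes the divisors of the Nevanlinna class in strictly pseudoconvex domains. Their theorem was extended to complex ellipsoids by Bonami and Charpentier \cite{BoC}, to finite type in $\bC^2$ by Chang, Nagel and Stein \cite{CNS}, and to convex domains of finite type in \cite{BCD,Cu,DM}. We prove it up to a logarithm in all smooth balanced pseudoconvex domains. We then show that it is false as it stands, both in finite type in $\bC^3$ and in infinite type in $\bC^2$. The obstruction is the function $f\log|f|$ with $f\in\cH^1$, a close relative of the products of $\cH^1$ and $BMOA$ functions studied in \cite{BG}.

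\smallskip
We write psh for plurisubharmonic, and exclude the constant $-\infty$. Unless another measure is indicated, functions are integrated against the Lebesgue measure $d\lambda$. The notation $A\lesssim B$ stands for $A\le CB$, and $A\approx B$ for a two-sided bound.

\section{Statements of results}

\subsection{The $L^1$ estimate}

\begin{thm}\label{main}
Let $\Omega\subset\bC^n$ be a pseudoconvex domain, and assume that $\phi-c|z|^2$ is psh in $\Omega$ for some $c>0$. Let $f$ be a $\db$-closed $(0,1)$-form, whose coefficients are locally integrable functions or measures, with $\int_\Omega|f|e^{-\phi}<\infty$. Then $\db u=f$ has a solution such that
$$\int_\Omega|u|e^{-\phi}\le\frac{C_n}{\sqrt c}\int_\Omega|f|e^{-\phi}.$$
If $\Omega$ is bounded and $\phi$ is only psh, the same holds with the constant $C_n\operatorname{diam}(\Omega)$. Here $C_n$ depends only on $n$.
\end{thm}

The second assertion follows from the first one by adding to $\phi$ the function $|z-z_0|^2/\operatorname{diam}(\Omega)^2$, with $z_0\in\Omega$.

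\subsection{Adapted geometry}

Let $\psi$ be smooth and strictly psh in a pseudoconvex domain $D$. The length of $f=\sum f_jd\bar z_j$ for the K\"ahler metric $\omega=i\p\db\psi$ is
$$|f|_\psi=\sup\Big\{\Big|\sum f_j\bar\xi_j\Big|:\ \sum\psi_{j\bar k}\xi_j\bar\xi_k\le1\Big\}.$$
We use H\"ormander's theorem in the following form \cite{H1,De}. If $\Psi-\gamma\psi$ is psh, $\gamma>0$, and $\db f=0$, then $\db u=f$ has a solution with
\begin{equation}\label{hor}
\int_D|u|^2e^{-\Psi}\le\frac1\gamma\int_D|f|_\psi^2e^{-\Psi},
\end{equation}
provided that the right hand side is finite.

Assume now that $D$ is bounded, smooth and strictly pseudoconvex, with a strictly psh defining function $\varrho$, and that $\phi\in C^\infty(\overline D)$ is psh. By the theorem of Cheng and Yau \cite[Section 4]{CY}, there is a unique smooth function $\psi$ such that
\begin{equation}\label{MA}
\det(\psi_{j\bar k})=e^{\psi-\phi},
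\end{equation}
$\psi+(n+1)\log(-\varrho)$ is bounded, and $\omega$ is comparable to $-i\p\db\log(-\varrho)$. These comparisons will only be used qualitatively: $\omega$ is complete, $\psi$ tends to $+\infty$ at the boundary, and the length of a constant form tends to $0$ there. The quantitative information is
\begin{equation}\label{ricci}
\Ric(\omega)=-\omega+i\p\db\phi\ge-\omega.
\end{equation}

\begin{thm}\label{inv}
Let $D,\phi,\psi$ be as in \eqref{MA}, and let $f$ be a $\db$-closed $(0,1)$-form, smooth on $\overline D$. Then $\db u=f$ has a solution such that
$$\int_D|u|e^{-\phi}\le C_n\int_D|f|_\psi e^{-\phi}.$$
\end{thm}

\subsection{Plurisubharmonic majorants}

Let $\Lip(L)$ be the set of real, locally Lipschitz functions $\ell$ on $D$ with $|\db\ell|_\psi\le L$ almost everywhere. Here is our substitute for outer functions. It does not require \eqref{MA}.

\begin{thm}\label{major}
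Let $D$ be a pseudoconvex domain, $\psi$ smooth and strictly psh, $\phi$ psh, and $\ell\in\Lip(L)$. Assume that $F=e^{\psi-\phi-\ell}$ has integral $1$. Then there is a function $G=e^{\Theta-\phi}$ such that
$$\Theta-\kappa\psi\ \text{ is psh},\qquad\int_DG=1,\qquad\int_D\frac{F^2}G\le C.$$
The constants $\kappa>0$ and $C$ depend only on $L$.
\end{thm}

\subsection{Zero sets of the Nevanlinna class}

By a \emph{smooth balanced domain} we mean $\Omega=\{\mathfrak h<1\}$, where $\mathfrak h$ is smooth and positive outside the origin and $\mathfrak h(tz)=|t|\mathfrak h(z)$ for $t\in\bC$. Let $\sigma$ be the surface measure on $\p\Omega$, and $\delta$ the distance to $\p\Omega$. A holomorphic function $F$ belongs to the Hardy space $\cH^p(\Omega)$, or to the Nevanlinna class $\cN(\Omega)$, when
$$\sup_{r<1}\int_{\p\Omega}|F(r\zeta)|^pd\sigma<\infty,\quad\text{or}\quad\sup_{r<1}\int_{\p\Omega}\log^+|F(r\zeta)|\,d\sigma<\infty.$$
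Divisors are effective, and are endowed with their area measure, counted with multiplicities. It is classical that the divisor $X$ of a nonzero function of $\cN(\Omega)$ satisfies the Blaschke condition $\int_X\delta<\infty$ (see \cite{Sk}).

\begin{thm}\label{zeros}
Let $\Omega$ be a smooth balanced pseudoconvex domain. Every divisor $X$ such that $\int_X\delta\,(1+|\log\delta|)^4<\infty$ is the divisor of a function of $\cN(\Omega)$.
\end{thm}

We do not claim that the exponent $4$ is optimal, but it cannot be replaced by $0$. Let
$$\Omega_1=\{(z,w)\in\bC^2\times\bC:\ |z_1|^{12}+|z_1|^4|z_2|^6+|z_2|^{12}+|w|^2<1\}.$$
This is a smooth balanced pseudoconvex domain. Its boundary is real analytic, hence of finite type \cite{DF}. It is a variant of the domain in which Herbort \cite{Her} found a logarithmic growth of the Bergman kernel.

\begin{thm}\label{counter}
There is a smooth closed complex hypersurface of $\Omega_1$ which satisfies the Blaschke condition, but is not the divisor of any function of $\cN(\Omega_1)$. The same happens in some smooth balanced pseudoconvex domain $\Omega_2\subset\bC^2$.
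\end{thm}

Both domains are contractible, so the obstruction is not topological.

\subsection{Weak factorization and Hankel operators}

Let $P_S$ be the Szeg\H o projection. As in \cite{BG}, the Hankel operator with symbol $b\in\cH^2$ is $h_b(g)=P_S(b\bar g)$.

\begin{thm}\label{nehari}
Some function of $\cH^1(\Omega_1)$ cannot be written as $\sum g_jh_j$ with $\sum\|g_j\|_{\cH^2}\|h_j\|_{\cH^2}<\infty$. Moreover, there is a Hankel operator $h_b$, bounded on $\cH^2(\Omega_1)$, whose symbol does not define a continuous linear form on $\cH^1(\Omega_1)$. In particular $b\notin P_S(L^\infty)$.
\end{thm}

\section{Construction of plurisubharmonic majorants}

In this section we prove Theorem \ref{major}. Given a function $\Phi$ on $D$, let $\cP(\Phi)$ be the set of functions $e^{\theta-\Phi}$ of integral $1$, with $\theta$ psh. This set is convex, and $\cP(\Phi)\subset\cP(\Phi+t\psi)$ for $t\ge0$. For two probability densities, positive almost everywhere, and $a>0$, we put
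$$I_a(F,G)=\int_DF^{1+a}G^{-a}.$$
By Jensen's inequality, $1\le I_a\le I_b$ when $a\le b$. H\"older's inequality gives
\begin{equation}\label{chain}
I_c(F,G)\le I_a(F,H)^xI_b(H,G)^{1-x},\quad c=\frac{ab}{1+a+b},\ x=\frac{1+b}{1+a+b}.
\end{equation}
Also, if $0<t<1$ and $H$ is the probability density proportional to $G^{1-t}F^t$, then $H\ge G^{1-t}F^t$, so that
\begin{equation}\label{mean}
I_a(F,H)\le I_a(F,G).
\end{equation}

We first treat small Lipschitz constants. The weight $|s|^{q-2}$ below is borrowed from the $L^{2/m}$ extension theorem of Berndtsson and P\u aun \cite{BP}, and the way of perturbing \eqref{hor} from Berndtsson and Charpentier \cite{BCh}.

\begin{lem}\label{small}
Let $\phi$ be psh, with $e^{-\phi}$ locally integrable. Let $\gamma>0$, $\ell_1,\ell_2\in\Lip(\sqrt\gamma/6)$ and $\Phi_i=\phi+\gamma\psi+\ell_i$. For every $F\in\cP(\Phi_1)$ there exists $G\in\cP(\Phi_2)$ with $I_{1/4}(F,G)\le19$.
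\end{lem}

\begin{proof}
Fix a pseudoconvex domain $D'\Subset D$ and a compact set $K\subset D'$. In the first two steps, integrals and the sets $\cP$ refer to $D'$. For $\eps>0$, let $B_\eps$ be the set of measurable functions $b:D'\to[0,1]$ which vanish outside $K$ and satisfy $\int bF\ge\eps$.

\smallskip
\emph{Step 1. For each $b\in B_\eps$ there is $G\in\cP(\Phi_2)$ with $\int bG\ge\eps^2/36$.}

For $0<q\le1$, let
$$\mu=\sup\Big\{\int b|s|^qe^{-\Phi_1}:\ s\text{ holomorphic in }D',\ \int|s|^qe^{-\Phi_1}\le1\Big\}.$$
Write $F=e^{\theta-\Phi_1}$. In a pseudoconvex domain, every psh function is a limit in $L^1_{\rm loc}$ of functions $N^{-1}\log|s|$, with $N$ a positive integer and $s$ holomorphic \cite[Theorem 4.2.13]{H2}. We apply this to $\theta$ in $D$. The approximating functions are uniformly bounded above on $D'$, and a subsequence converges almost everywhere. By dominated convergence, we can fix $q$ such that $\mu\ge\eps/2$.

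Since $b$ has compact support, Montel's theorem and Fatou's lemma give an extremal function $s$, with $\int|s|^qe^{-\Phi_1}=1$. Put
$$\Psi=\phi+\gamma\psi+(2-q)\log|s|,$$
and let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(D',e^{-\Psi})$. Let $h$ be holomorphic with $\|h\|<\infty$. The function $t\mapsto\int(b-\mu)|s+th|^qe^{-\Phi_1}$ is nonpositive on $\bC$ and vanishes at $0$. We can differentiate it at $0$ under the integral sign, because
$$\big||s+th|^q-|s|^q\big|\le|t||h||s|^{q-1}$$
and $|h||s|^{q-1}e^{-\Phi_1}$ is integrable by the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{euler}
\int(b-\mu)\,h\,\bar s\,e^{-\Psi-\ell_1}=0.
\end{equation}

Let $\chi=\ell_1-\ell_2/2$ and $S=se^{-\ell_2/2}$; the functions $\ell_i$ are bounded on $D'$. We take for $h$ the orthogonal projection of $Se^\chi=se^{\ell_1-\ell_2}$ onto the holomorphic functions in $L^2(e^{-\Psi-\chi})$. Then $v=S-he^{-\chi}$ is orthogonal to the holomorphic functions in $L^2(e^{-\Psi})$. So it is the solution of minimal norm for the datum
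$$\db v=S\,\db(\ell_1-\ell_2)-v\,\db\chi.$$
By \eqref{hor}, $\|v\|\le\frac13\|S\|+\frac14\|v\|$, and thus $\|v\|\le\frac12\|S\|$. Now \eqref{euler} reads $\mu\langle S-v,S\rangle=\langle S-v,bS\rangle$, which gives $\frac\mu2\|S\|^2\le\frac32\|S\|\|bS\|$. Therefore
$$\int b|s|^qe^{-\Phi_2}\ge\|bS\|^2\ge\frac{\mu^2}9\|S\|^2\ge\frac{\eps^2}{36}\int|s|^qe^{-\Phi_2},$$
and we take $G$ proportional to $|s|^qe^{-\Phi_2}$.

\smallskip
\emph{Step 2. There is $G\in\cP(\Phi_2)$ with $\int_KF^{5/4}G^{-1/4}\le19$.}

The set $B_\eps$ is convex and weak$^*$ compact in $L^\infty$, the set $\cP(\Phi_2)$ is convex, and $\int bG$ is bilinear and separately continuous. By the minimax theorem \cite{Si}, there is a single $G_\eps\in\cP(\Phi_2)$ such that $\int bG_\eps\ge\eps^2/37$ for all $b\in B_\eps$. (If $B_\eps$ is empty, any $G_\eps$ will do.) Let
$$G=\sum_{j\ge1}2^{-j}G_{2^{-j}}.$$
By the mean value inequality, the functions $e^{\Phi_2}G_\eps$ are locally uniformly bounded, so $G\in\cP(\Phi_2)$. Let $E\subset K$ and $x=\int_EF>0$. Choosing $j$ with $2^{-j}\le x\le2^{1-j}$, we get $\int_EG\ge x^3/296$. For $E=K\cap\{F>tG\}$ we also have $\int_EG\le x/t$, so that $x\le18t^{-1/2}$. It follows that
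$$\int_KF^{5/4}G^{-1/4}\le1+\frac{18}4\int_1^\infty t^{-5/4}dt=19.$$

\emph{Step 3.} Let $K$ and $D'$ exhaust $D$, and write $e^{\theta_k-\Phi_2}$ for the functions given by Step 2. The $\theta_k$ are locally uniformly bounded above. By the last inequality, no subsequence tends to $-\infty$ locally uniformly. So a subsequence converges almost everywhere to a psh function $\theta_\infty$. By Fatou's lemma, $G=e^{\theta_\infty-\Phi_2}$ satisfies $\int_DG\le1$ and $\int_DF^{5/4}G^{-1/4}\le19$. Normalizing $G$ can only decrease the last integral.
\end{proof}

Next we allow any Lipschitz constant, and we gain positivity instead of spending it.

\begin{lem}\label{large}
Let $\phi$ be as in Lemma \ref{small}, $\ell\in\Lip(L)$ and $F\in\cP(\phi-\psi+\ell)$. There exists $G\in\cP(\phi-\kappa_0\psi)$ with $I_c(F,G)\le C$, where $\kappa_0>0$, $c\in(0,1)$ and $C$ depend only on $L$.
\end{lem}

\begin{proof}
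We may assume that $L\ge1$. Put
$$\eta=\frac1{72L^2},\quad\gamma=\frac\eta2,\quad\gamma_0=36L^2,\quad\gamma_{k+1}=\max\{\gamma,(1-\eta)\gamma_k\}.$$
Then $\pm\eta\ell\in\Lip(\sqrt\gamma/6)$. Let us say that $G$ \emph{controls} $F$ when $I_a(F,G)\le C$ for some $a>0$ and $C$ which depend only on $L$ and on the number of steps already performed.

As $F\in\cP(\phi+\gamma_0\psi+\ell)$, Lemma \ref{small} gives $G_0\in\cP(\phi+\gamma_0\psi)$ which controls $F$. Assume that $G_k\in\cP(\phi+\gamma_k\psi)$ controls $F$. The density proportional to $G_k^{1-\eta}F^\eta$ belongs to $\cP(\phi+\gamma_{k+1}\psi+\eta\ell)$, and controls $F$ by \eqref{mean}. We apply Lemma \ref{small} to it, with $\ell_1=\eta\ell$ and $\ell_2=0$. By \eqref{chain}, we obtain $G_{k+1}\in\cP(\phi+\gamma_{k+1}\psi)$ which controls $F$.

After a number of steps that depends only on $L$, we have $\gamma_k=\gamma$. One more use of Lemma \ref{small}, with $\ell_1=0$ and $\ell_2=-\eta\ell$, gives $H\in\cP(\phi+\gamma\psi-\eta\ell)$ which controls $F$. Let $G$ be the density proportional to $(HF^\eta)^{1/(1+\eta)}$. It controls $F$ by \eqref{mean}. The terms in $\ell$ cancel, and $G\in\cP(\phi-\kappa_0\psi)$ with $\kappa_0=(\eta-\gamma)/(1+\eta)>0$.
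\end{proof}

\begin{proof}[Proof of Theorem \ref{major}]
It remains to raise the exponent $c$ to $1$. This is possible because the constants do not depend on $\phi$. Let $c,\kappa_0,C$ be given by Lemma \ref{large} for the Lipschitz constant $2L$. Assume that $0<a<1$ and that $G_1=e^{\Theta_1-\phi}\in\cP(\phi)$ satisfies $J:=I_a(F,G_1)<\infty$. With $\phi'=\phi+a\Theta_1$, the function
$$F'=J^{-1}F^{1+a}G_1^{-a}=J^{-1}e^{(1+a)(\psi-\ell)-\phi'}$$
belongs to $\cP(\phi'-\psi+(1+a)\ell)$, and $e^{-\phi'}$ is locally integrable. Lemma \ref{large} gives a probability density $G_2=e^{\Theta_2-\phi'}$, with $\Theta_2-\kappa_0\psi$ psh and $I_c(F',G_2)\le C$. Define $a'<3$ by $1+a'=(1+a)(1+c)$, and let
$$G_3=G_1^{a(1+c)/a'}G_2^{c/a'}=\exp\Big(\frac{a\Theta_1+c\Theta_2}{a'}-\phi\Big).$$
Then $\int G_3\le1$ by H\"older's inequality, and $\int F^{1+a'}G_3^{-a'}\le CJ^{1+c}$. After normalization, $G_3\in\cP(\phi-\kappa\psi)$ with $\kappa=c\kappa_0/3$, and $I_{a'}(F,G_3)\le CJ^{1+c}$.

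We start from $a=c$, using Lemma \ref{large}, and repeat this operation until $a'\ge1$. The number of repetitions depends only on $L$, and $I_1\le I_{a'}$.
\end{proof}

\section{Proof of the $L^1$ estimates}\label{L1}

Let $D,\phi,\psi$ be as in \eqref{MA}. In this section, constants depend only on $n$. Up to a constant factor, the volume of $\omega$ is $dV=e^{\psi-\phi}d\lambda$. Let $\Delta=\sum\psi^{j\bar k}\p_j\p_{\bar k}$, which is half of the Laplace--Beltrami operator.

We view functions as sections of the trivial line bundle with the metric $|u|_*=|u|e^{-\psi}$, and we put $|f|_*=|f|_\psi e^{-\psi}$ for forms. Then
$$\int|u|_*dV=\int|u|e^{-\phi},\qquad\int|f|_*dV=\int|f|_\psi e^{-\phi}.$$
For $n=1$ and $\phi=0$, this is the identification of integrable functions with quadratic differentials, familiar from the work of Ahlfors and Bers.

Let $\Box=\db\db^*+\db^*\db$ for these metrics. Since $\omega$ is complete, $\Box$ is essentially self-adjoint, and $e^{-t\Box}$ commutes with $\db$. The curvature of the bundle is $2\omega$, so the Bochner--Kodaira formula (see \cite[Section 1.4]{MM}) reads $2\Box=\nabla^*\nabla+\mathcal R$, with $\mathcal R=-2n$ on sections and $\mathcal R=\Ric+4-2n$ on $(0,1)$-forms. In both cases $\mathcal R\ge-2n$, by \eqref{ricci}. Thus $g_t=e^{-t\Box}g$ satisfies
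\begin{equation}\label{kato}
(\p_t-\Delta)|g_t|_*^2\le2n|g_t|_*^2-|\nabla g_t|_*^2,\qquad|g_t|_*\le e^{nt}e^{t\Delta}|g|_*.
\end{equation}
The second inequality is the Kato--Simon domination of semigroups \cite[Chapter VII]{Gu}.

\begin{lem}\label{smooth}
Let $f\neq0$ be as in Theorem \ref{inv}, and $M=\int|f|_*dV$. Then $f=\db u_0+f_1$, where $\int|u_0|_*dV\lesssim M$ and $|f_1|_*\le\rho$, for a positive function $\rho$ such that $\log\rho\in\Lip(2n)$ and $\int\rho\,dV\lesssim M$.
\end{lem}

\begin{proof}
The form $f$ is closed and square integrable. So $f=\db u_0+f_1$ with
$$f_1=e^{-\Box}f,\qquad u_0=\int_0^1\db^*e^{-t\Box}f\,dt.$$
We estimate $u_0$ by Bernstein's method. Let $g$ be a smooth section with compact support and $|g|_*\le1$, and let $W=|g_t|_*^2+t|\db g_t|_*^2$. We apply \eqref{kato} to $g$ and to $\db g$. It shows that $W$ is bounded for $0\le t\le1$ and, since $|\db g_t|_*\le|\nabla g_t|_*$, that $(\p_t-\Delta)W\le2nW$. As $\Delta\psi=n$ and $\psi$ is an exhaustion, the maximum principle applies to $e^{-2nt}W-\eps(\psi+(n+1)t)$. Letting $\eps\to0$, we get $W\le e^{2n}$. Hence
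$$|\langle\db^*e^{-t\Box}f,g\rangle|=|\langle f,\db g_t\rangle|\le e^nt^{-1/2}M,$$
and $\int|u_0|_*dV\le2e^nM$.

Let $d$ be the distance of $\omega$, and $V(y)$ the volume of the ball of center $y$ and radius $1$. By \eqref{ricci} and the Bishop--Gromov inequality, the ball of center $y$ and radius $r$ has volume at most $Ce^{r\sqrt{2n-1}}V(y)$. In particular,
$$V(y)\lesssim e^{2nd(x,y)}V(x),\qquad\int e^{-2nd(x,y)}dV(x)\lesssim V(y).$$
By \cite[Corollary 3.1]{LY}, the kernel of $e^\Delta$ is bounded by
$$C(V(x)V(y))^{-1/2}e^{-d(x,y)^2/C}\lesssim V(y)^{-1}e^{-2nd(x,y)}.$$
So \eqref{kato} gives $|f_1|_*\le\rho$, where
$$\rho(x)=C\int\frac{e^{-2nd(x,y)}}{V(y)}|f(y)|_*\,dV(y).$$
We have $\int\rho\,dV\lesssim M$ and $\rho(x)\le e^{2nd(x,x')}\rho(x')$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inv}]
It is enough to solve $\db u_1=f_1$. Let $F$ be the probability density proportional to $\rho e^{\psi-\phi}$, so that $|f_1|_\psi e^{-\phi}\lesssim MF$. Let $G=e^{\Theta-\phi}$ be given by Theorem \ref{major}, with $L=2n$. We use \eqref{hor} with $\Psi=\Theta+\phi$, that is, $e^{-\Psi}=e^{-2\phi}/G$. Since $\int G=1$, the solution satisfies
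$$\Big(\int|u_1|e^{-\phi}\Big)^2\le\int\frac{|u_1|^2e^{-2\phi}}G\lesssim M^2\int\frac{F^2}G\lesssim M^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first check that, in the setting of \eqref{MA},
\begin{equation}\label{schwarz}
|f|_\psi\le c^{-1/2}|f|\quad\text{when $\phi-c|z|^2$ is psh.}
\end{equation}
Let $\alpha$ be a constant $(1,0)$-form of Euclidean length $1$, and $v=|\bar\alpha|_\psi^2$. Let $\xi$ be the vector dual to $\alpha$ for $\omega$. Its squared length for $\omega$ is $v$, and $v=\alpha(\xi)\le|\xi|$. Bochner's inequality for the holomorphic form $\alpha$ and \eqref{ricci} give
$$\Delta\log v\ge\Ric(\xi,\bar\xi)/v\ge-1+cv.$$
Since $v$ tends to $0$ at the boundary, it has an interior maximum, where $cv\le1$. This proves \eqref{schwarz}.

Now we exhaust $\Omega$ by smooth strictly pseudoconvex domains $D_k\Subset\Omega$. By convolution we get $\phi_k\in C^\infty(\overline{D_k})$ decreasing to $\phi$, with $\phi_k-c|z|^2$ psh. A convolution at a sufficiently small scale then gives closed forms $f_k$, smooth on $\overline{D_k}$, which tend weakly to $f$ and satisfy
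$$\int_{D_k}|f_k|e^{-\phi_k}\le2\int_\Omega|f|e^{-\phi}.$$
Let $u_k$ be the solutions given by Theorem \ref{inv}. By \eqref{schwarz}, they satisfy the required estimate in $D_k$ for the weight $\phi_k$.

The sequences $u_k$ and $\db u_k$ are bounded in $L^1_{\rm loc}$. For a test function $\chi$, the function $\chi u_k$ is the convolution of $\db(\chi u_k)$ with the Bochner--Martinelli kernel, which is locally integrable. So $u_k$ is relatively compact in $L^1_{\rm loc}$. A subsequence converges there and almost everywhere to a solution of $\db u=f$, and we conclude by Fatou's lemma.
\end{proof}

\section{A sufficient condition for zero sets}

We prove Theorem \ref{zeros}. As $\Omega$ is contractible and pseudoconvex, $X$ is the divisor of a holomorphic function $F_0$. Put $U=\log|F_0|$. Its Euclidean Laplacian $\Delta_0U$ is a constant multiple of the area measure of $X$. Let
$$R=\sum z_j\p_j,\qquad f=\db(RU)=\sum U_{j\bar k}z_j\,d\bar z_k.$$

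It is enough to find $\beta\in L^1(\Omega)$ with $\db\beta=f$. Indeed, $RU-\beta$ is then holomorphic, and may be written $a+Rh$ with $a\in\bC$ and $h$ holomorphic. The function $F=F_0e^{-2h}$ has divisor $X$, and $R\log|F|=\beta+a$ is integrable in $\Omega$. Integrating along rays, we see that $F\in\cN(\Omega)$.

For small $\eps>0$, the domain $D=\{\mathfrak h^2+\eps|z|^2<1\}\Subset\Omega$ is balanced and strictly pseudoconvex. Let $\psi$ solve \eqref{MA} in $D$, with $\phi=0$. We claim that
\begin{equation}\label{claim}
\int_D|f|_\psi\le C,
\end{equation}
where, here and below, constants do not depend on $\eps$. The seminorm $|\cdot|_\psi$, extended by $0$ outside $D$, is continuous, so such a bound also holds for sufficiently fine regularizations of $f$. Theorem \ref{inv} and the compactness argument of Section \ref{L1} then give $\beta$.

To prove \eqref{claim} we need some information on $\psi$. By uniqueness, it is invariant under $z\mapsto e^{i\theta}z$. So $\psi(tz)$ is convex and increasing in $\log t$, and the functions
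$$\tau=1+\psi-\psi(0),\qquad m=n+R\psi$$
are real, with $\tau\ge1$ and $m\ge n$. Let $\delta_D$ be the distance to $\p D$.

\begin{lem}\label{geom}
We have $\Delta m=m$, and
$$|\db\psi|_\psi\lesssim\tau,\qquad|\db m|_\psi\lesssim m,\qquad\tau\lesssim1+|\log\delta_D|,\qquad1/m\lesssim\delta_D.$$
\end{lem}

\begin{proof}
The identity is obtained by applying $R$ to $\log\det(\psi_{j\bar k})=\psi$. So $\tau+nt$ and $e^tm$ are positive solutions of $\p_tv=\Delta v$. For such solutions, \eqref{ricci} and \cite[Theorem 1.3]{LY} give $|\db\log v|_\psi^2\lesssim1+|\p_t\log v|$ at $t=1$. This proves the first two bounds.

We compare $\psi$, by the maximum principle, with the explicit solutions of \eqref{MA} in a ball containing $\overline\Omega$ and in balls contained in $D$. This gives $-C\le\psi\le C-2n\log\delta_D$, hence the third bound.

Finally, $|\db m|_\psi^2=\sum\psi_{j\bar k}z_j\bar z_k=\bar Rm$. So $0\le t\,\p_t[m(tz)]\lesssim m(tz)^2$. Since $\psi$ is unbounded on each ray, $1/m$ tends to $0$ at the end of the ray. The last bound follows by integration.
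\end{proof}

The matrix $(U_{j\bar k})$ is positive, so the Cauchy--Schwarz inequality gives
$$|f|_\psi\lesssim\frac{\tau^4}m\,\Delta_0U+\frac m{\tau^4}\,\Delta U.$$
By Lemma \ref{geom} and the inequality $\delta_D\le\delta$, we have $\tau^4/m\lesssim\delta(1+|\log\delta|)^4$. So the integral of the first term is bounded by hypothesis.

The second term plays the role of the Malliavin condition in \cite{Sk}. Let $0\le\chi\le1$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The function $\rho_T=\chi(\tau-T)\,m\tau^{-4}e^{-\psi}$ has compact support and is circle invariant. By Lemma \ref{geom}, $|\Delta\rho_T|\lesssim m\tau^{-2}e^{-\psi}$. Let $U^\#(z)$ be the mean of $U(e^{i\theta}z)$. We have $\int\rho_T\Delta U\,dV=\int U^\#\Delta\rho_T\,dV$, and letting $T\to\infty$ we get
\begin{equation}\label{mall}
\int_D\frac m{\tau^4}\,\Delta U\lesssim\int_D|U^\#|\frac m{\tau^2}.
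\end{equation}

On $\frac12\Omega$ the function $m$ is bounded, by convexity and the bound for $\tau$ on $\frac34\Omega$. So this region gives a bounded contribution. For $\zeta\in\p\Omega$, let $N(\zeta)=\sup_{1/2\le t<1}|U^\#(t\zeta)|$. The function $U^\#(t\zeta)$ increases with $t$. Its integral over $\p\Omega$ stays bounded for $1/2\le t<1$, by Jensen's formula in the discs through the origin and the Blaschke condition. Hence $N\in L^1(\sigma)$. On the ray through $\zeta$ we have $m=n+\frac t2\p_t\tau$, so that $\int m\tau^{-2}dt\le n+\frac12$. In polar coordinates, the right hand side of \eqref{mall} is therefore at most $C+C\int N\,d\sigma$. This proves \eqref{claim} and Theorem \ref{zeros}. \qed

\section{Failure of the Henkin--Skoda theorem}

For a monomial $p$, let
$$\osc(p)=\inf_{c\in\mathbb R}\ \frac1{\|p\|_{L^1(\sigma)}}\int_{\p\Omega}|p|\,\big|\log|p|-c\big|\,d\sigma.$$
This does not change when $p$ is multiplied by a constant. The next proposition transplants Lindel\"of's observation that half of the zeros of $\sin\pi t$ do not form the zero set of a function of exponential type.

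\begin{prop}\label{crit}
Let $\Omega$ be a smooth balanced Reinhardt domain for which $\osc$ is unbounded on monomials. There exists $f\in\cH^1(\Omega)$ such that $X=f^{-1}(\{1,2,\dots\})$ is a smooth hypersurface, satisfies the Blaschke condition, and is not the divisor of a function of $\cN(\Omega)$.
\end{prop}

\begin{proof}
Choose monomials $f_j$, $j\ge1$, with distinct nonzero exponents, such that $\osc(f_j)\ge4^j$ and $\|f_j\|_{L^1(\sigma)}\approx2^{-j}$. Let $f=\sum f_j$. By Sard's theorem, after multiplying all the $f_j$ by the same constant, we may assume that the positive integers are regular values of $f$. Put
$$E(t)=\frac1{\Gamma(1-t)},\qquad S(t)=\frac{\sin\pi t}{\pi t},\qquad\Lambda(t)=t\log|t|.$$
Then $X$ is smooth, and is the divisor of $E(f)$. It is contained in the divisor of $S(f)$, which belongs to $\cN(\Omega)$ since $|S(t)|\le e^{\pi|t|}$. So $X$ satisfies the Blaschke condition.

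We need two elementary inequalities. The first one is
\begin{equation}\label{stirling}
\big|\log|E(t)|-\re\Lambda(t)\big|\le C(1+|t|)+\big|\log|S(t)|\big|.
\end{equation}
It follows from Stirling's formula, directly when $\re t\le0$, and through $E(t)=S(t)\Gamma(1+t)$ when $\re t\ge0$. Next, $\Lambda(a+b)-\Lambda(a)-\Lambda(b)$ is continuous and homogeneous of degree $1$, hence bounded by $C(|a|+|b|)$, as in Kalton and Peck \cite{KP}. We take $a=f_j$, $b=\sum_{i>j}f_i$ and sum over $j$. This gives
\begin{equation}\label{kp}
\Big|\Lambda(f)-\sum\Lambda(f_j)\Big|\le C\sum j|f_j|.
\end{equation}
All these series converge locally uniformly.

Assume that $F\in\cN(\Omega)$ has divisor $X$. Then $F=E(f)e^{-h}$ with $h$ holomorphic. Since $F$ and $S(f)$ belong to $\cN(\Omega)$ and do not vanish at $0$, the functions $\log|F(r\,\cdot)|$ and $\log|S(f(r\,\cdot))|$ are bounded in $L^1(\sigma)$. By \eqref{stirling} and \eqref{kp}, the same is true of $Y(r\,\cdot)$, where
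$$Y=\re\Big(\sum\Lambda(f_j)-h\Big).$$
We decompose $Y$ under the action of the torus. The component which has the character of $f_j$ is $\frac12f_j(\log|f_j|-c_j)$, for some constant $c_j$. Taking a component does not increase the norm in $L^1(\sigma)$. Letting $r\to1$, we find that $\|f_j\|_{L^1(\sigma)}\osc(f_j)$ is bounded, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Both domains have the form $\{P(z)+|w|^2<1\}$, with $\nabla P\ne0$ where $P=1$. On the boundary, $w=(1-P)^{1/2}e^{i\theta}$ and
$$d\sigma=\big(1-P+\tfrac14|\nabla P|^2\big)^{1/2}d\lambda(z)\,d\theta\approx d\lambda(z)\,d\theta.$$

For $\Omega_1$ we take $p_k=z_1^2z_2^4w^k$, with $k$ large. We use the variables $s=|z_1|^4|z_2|^6$ and $x=\log|z_2|$. After integration in the angles,
\begin{equation}\label{vars}
|z_1^2z_2^4|\,d\lambda(z)=C\,ds\,dx,\qquad|z_2|\,d\lambda(z)=Cs^{-1/2}ds\,dx.
\end{equation}
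On the boundary, $\frac16\log s\le x\le0$ and $|w|^k\le e^{-ks/2}$. So
$$\|p_k\|_{L^1(\sigma)}\lesssim\int_0^1e^{-ks/2}\log(1/s)\,ds\lesssim k^{-1}\log k.$$
Consider the region where $\frac1{2k}<s<\frac1k$ and $-\frac19\log k<x<-\frac1{12}\log k$. There $P<3/k$, so that $|w|^k\approx1$ and $\log|p_k|=x-\frac12\log k+O(1)$. For every $c$, this region contributes at least a constant times $k^{-1}(\log k)^2$ to the integral in $\osc(p_k)$. Hence $\osc(p_k)\gtrsim\log k$, and Proposition \ref{crit} applies.

To define $\Omega_2$, let $\chi$ be smooth and convex, with $\chi(t)=0$ for $t\le-1$ and $\chi(t)=t$ for $t\ge1$. We put
$$P(z)=\sum_{j\ge1}\frac4{k_j}\,\chi(\log|z|+2^j),\qquad k_j=2^{4^j},\quad z\in\bC.$$
The series converges locally uniformly with all its derivatives. Its sum is subharmonic, has positive radial derivative for $z\neq0$, and tends to infinity. So $\Omega_2$ is a smooth balanced pseudoconvex Reinhardt domain.

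Take $p=w^{k_j}$ and $x=\log|z|+2^j$. Then $d\lambda(z)=A_je^{2x}dx$ after integration in the angle, for a constant $A_j$. On the boundary, $x\le2^j+C$ and $|p|\le\min(1,e^{-2x})$, so $\|p\|_{L^1(\sigma)}\lesssim2^jA_j$. For $1\le x\le2^{j-1}-1$, the terms of index less than $j$ vanish, and $k_jP=4x+O(1)$. Thus $\log|p|=-2x+O(1)$ in this region, which contributes at least a constant times $4^jA_j$ to the integral in $\osc(p)$ when $j$ is large. Hence $\osc(p)\gtrsim2^j$.
\end{proof}

\section{Failure of weak factorization}

We finish with the proof of Theorem \ref{nehari}. Norms are taken on $\p\Omega_1$, and $k\ge4$. By \eqref{vars},
\begin{equation}\label{one}
\|z_2w^k\|_1\lesssim\int_0^1e^{-ks/2}s^{-1/2}\log(1/s)\,ds\lesssim k^{-1/2}\log k.
\end{equation}
We have $P<3/k$ in the bidiscs of radii $(k^{-1/12},k^{-1/9})$ and $(k^{-1/8},k^{-1/12})$. Integrating over the first one and the second one respectively, we get
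$$\|w^k\|_2\gtrsim k^{-7/36},\qquad\|z_2w^k\|_2\gtrsim k^{-7/24}.$$

Let $L_k(F)$ be the Taylor coefficient of $z_2w^k$ in $F$. This monomial factors only as $w^i\cdot z_2w^{k-i}$. The monomials are orthogonal, and their norms decrease with the exponent of $w$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{two}
|L_k(gh)|\le\frac{2\|g\|_2\|h\|_2}{\|w^k\|_2\|z_2w^k\|_2}\lesssim k^{35/72}\|g\|_2\|h\|_2,\qquad g,h\in\cH^2(\Omega_1).
\end{equation}

Fix $a$ with $\frac{35}{72}<a<\frac12$, and let $k$ run over the powers of $4$. The function $\sum k^az_2w^k$ belongs to $\cH^1(\Omega_1)$ by \eqref{one}, and has no weak factorization by \eqref{two}. In the same way, $L=\sum k^{-a}L_k$ satisfies $|L(gh)|\lesssim\|g\|_2\|h\|_2$. Taking $h=1$, we see that $L=\langle\cdot,b\rangle$ for some $b\in\cH^2(\Omega_1)$. Since $\langle h,h_b(g)\rangle=L(gh)$ for polynomials, $h_b$ is bounded. But $L(z_2w^k)=k^{-a}$, so $L$ is not continuous on $\cH^1(\Omega_1)$, by \eqref{one}. \qed

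\begin{thebibliography}{CRW}

\bibitem[Be]{Be} B. Berndtsson, \emph{Weighted estimates for $\db$ in domains in $\bC$}, Duke Math. J. 66 (1992).

\bibitem[BCh]{BCh} B. Berndtsson and Ph. Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. 235 (2000).

\bibitem[BP]{BP} B. Berndtsson and M. P\u aun, \emph{Bergman kernels and subadjunction}, arXiv:1002.4145.

\bibitem[BoC]{BoC} A. Bonami and Ph. Charpentier, \emph{Solutions de l'\'equation $\db$ et z\'eros de la classe de Nevanlinna dans certains domaines faiblement pseudo-convexes}, Ann. Inst. Fourier 32 (1982).

\bibitem[BG]{BG} A. Bonami and S. Grellier, \emph{Hankel operators and weak factorization for Hardy--Orlicz spaces}, Colloq. Math. 118 (2010).

\bibitem[BD]{BD} P. Bonneau and K. Diederich, \emph{Integral solution operators for the Cauchy--Riemann equations on pseudoconvex domains}, Math. Ann. 286 (1990).

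\bibitem[BCD]{BCD} J. Bruna, Ph. Charpentier and Y. Dupain, \emph{Zero varieties for the Nevanlinna class in convex domains of finite type in $\bC^n$}, Ann. of Math. 147 (1998).

\bibitem[CNS]{CNS} D.-C. Chang, A. Nagel and E. M. Stein, \emph{Estimates for the $\db$-Neumann problem in pseudoconvex domains of finite type in $\bC^2$}, Acta Math. 169 (1992).

\bibitem[CY]{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. 33 (1980).

\bibitem[CRW]{CRW} R. Coifman, R. Rochberg and G. Weiss, \emph{Factorization theorems for Hardy spaces in several variables}, Ann. of Math. 103 (1976).

\bibitem[Cu]{Cu} A. Cumenge, \emph{Zero sets of functions in the Nevanlinna or the Nevanlinna--Djrbachian classes}, Pacific J. Math. 199 (2001).

\bibitem[De]{De} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

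\bibitem[DF]{DF} K. Diederich and J. E. Forn\ae ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. 107 (1978).

\bibitem[DM]{DM} K. Diederich and E. Mazzilli, \emph{Zero varieties for the Nevanlinna class on all convex domains of finite type}, Nagoya Math. J. 163 (2001).

\bibitem[Du]{Du} Y.-H. Du, \emph{Failure of bounded $\db$-solvability on pseudoconvex domains of finite type}, arXiv:2611.03127.

\bibitem[FS1]{FS1} J. E. Forn\ae ss and N. Sibony, \emph{On $L^p$ estimates for $\db$}, Proc. Sympos. Pure Math. 52, Part 3 (1991).

\bibitem[FS2]{FS2} J. E. Forn\ae ss and N. Sibony, \emph{Smooth pseudoconvex domains in $\bC^2$ for which the corona theorem and $L^p$ estimates for $\db$ fail}, in Complex Analysis and Geometry, Plenum, 1993.

\bibitem[G\"u]{Gu} B. G\"uneysu, \emph{Covariant Schr\"odinger Semigroups on Riemannian Manifolds}, Birkh\"auser, 2017.

\bibitem[He]{He} G. M. Henkin, \emph{H. Lewy's equation and analysis on a pseudoconvex manifold II}, Mat. Sb. 102 (1977).

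\bibitem[Her]{Her} G. Herbort, \emph{Logarithmic growth of the Bergman kernel for weakly pseudoconvex domains in $\bC^3$ of finite type}, Manuscripta Math. 45 (1983).

\bibitem[H1]{H1} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\db$ operator}, Acta Math. 113 (1965).

\bibitem[H2]{H2} L. H\"ormander, \emph{Notions of Convexity}, Birkh\"auser, 1994.

\bibitem[KP]{KP} N. J. Kalton and N. T. Peck, \emph{Twisted sums of sequence spaces and the three space problem}, Trans. Amer. Math. Soc. 255 (1979).

\bibitem[Ke]{Ke} N. Kerzman, \emph{H\"older and $L^p$ estimates for solutions of $\db u=f$ in strongly pseudoconvex domains}, Comm. Pure Appl. Math. 24 (1971).

\bibitem[LY]{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

\bibitem[MM]{MM} X. Ma and G. Marinescu, \emph{Holomorphic Morse Inequalities and Bergman Kernels}, Birkh\"auser, 2007.

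\bibitem[Si]{Si} M. Sion, \emph{On general minimax theorems}, Pacific J. Math. 8 (1958).

\bibitem[Sk]{Sk} H. Skoda, \emph{Valeurs au bord pour les solutions de l'op\'erateur $d''$, et caract\'erisation des z\'eros des fonctions de la classe de Nevanlinna}, Bull. Soc. Math. France 104 (1976).

\end{thebibliography}

\end{document}
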